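\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{paralist}
\usepackage{hyperref}

\numberwithin{equation}{section}
\numberwithin{figure}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\md}{\mathrm{mid}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\PTAS}{\textsf{PTAS}}

\title{Approximation Schemes for the Treewidth of\\
Planar and Minor-Free Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a polynomial time approximation scheme for the treewidth of
planar graphs. For an $n$-vertex planar graph, it deterministically
computes a tree decomposition of width at most $1+\eps$ times the
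optimum, in $n^{O(1/\eps)}$ time. To our knowledge, this is the first
improvement on the ratio $3/2$ that follows from the 1994 branchwidth
algorithm of Seymour and Thomas. The algorithm searches over cuts that
have a short encoding, an idea that Adamaszek, Har-Peled and Wiese
used for independent sets of polygons. Here, each separator of an
optimal decomposition is replaced by $O(1/\eps)$ shortest curves
through a sample of its points.

The scheme extends to graphs of bounded genus, and further to every
class of graphs that excludes a fixed minor. For such classes in
general, the previous guarantee was a constant factor that grows with
the excluded minor.
\end{abstract}

\section{Introduction}

This paper is about the \emph{Treewidth} problem. The input is a graph
$G=(V,E)$ with $n$ vertices. A \emph{tree decomposition} of $G$ is a
tree whose nodes carry subsets of $V$, called \emph{bags}, such that
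every edge lies in some bag, and the bags containing any one vertex
form a nonempty subtree. Its \emph{width} is the largest size of a
bag, minus one. The task is to find a tree decomposition of minimum
width. This minimum is the \emph{treewidth} $\tw(G)$.

Tree decompositions are the starting point for
\begin{inparaenum}[(i)]
\item dynamic programming on graphs,
\item inference in graphical models, and
\item contraction of tensor networks.
\end{inparaenum}
In each case the width appears in the exponent of the running time, so
constant factors in the width matter.

\paragraph*{General graphs.}
Arnborg, Corneil and Proskurowski \cite{acp} proved that the problem
is NP-hard. They also showed how to find a decomposition of width $k$,
if there is one, in $n^{k+O(1)}$ time. The best polynomial time ratio
we know of is $O(\sqrt{\log \tw})$, due to Feige, Hajiaghayi and Lee
\cite{fhl}. There is no polynomial time approximation scheme (\PTAS)
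unless $\mathrm{P}=\mathrm{NP}$ \cite{bonnet}, and no constant factor
approximation under the small set expansion hypothesis \cite{wapl}. If
time exponential in the treewidth is allowed, one can get the exact
value \cite{bodlaender}, or faster, a ratio of $1+\eps$ \cite{kl} or
$2$ \cite{korhonen}.

\paragraph*{Planar graphs.}
Seymour and Thomas \cite{st94} compute an optimal \emph{branch}
decomposition of a planar graph in polynomial time. Branchwidth
determines treewidth up to a factor of $3/2$ \cite{rs10}, so this
gives a $3/2$-approximation. Later algorithms are faster but have
larger ratios, see for example \cite{kt}. We are not aware of any
polynomial time algorithm with a ratio below $3/2$.

\paragraph*{Other minor-closed classes.}
Demaine \emph{et al.}\ \cite{dhnrt} extended the ratio $3/2$ to graphs
that exclude a minor drawable with a single crossing. For graphs of
bounded genus, and for graphs excluding an arbitrary fixed minor $H$,
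Feige \emph{et al.}\ \cite{fhl} obtained a constant ratio that grows
with the genus or with $H$. For branchwidth, Thilikos and Wiederrecht
\cite{tw} obtained an additive approximation on classes that exclude
both a toroidal and a projective planar graph.

\paragraph*{The challenge.}
The factor $3/2$ comes from comparing two different parameters, so no
algorithm for branchwidth can remove it. The other standard method
cuts the graph recursively along balanced separators. Its bags hold
several separators at once, each about as large as the treewidth, so
it also loses a constant factor. Dynamic programming over all
separators loses nothing. However, a planar graph can have treewidth
$\Theta(\sqrt n)$, and then there are far too many separators to try.

\begin{figure}[t]
\centering
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|l|l|l|l|}
\hline
Graphs & Approximation & Ref & Running time\\
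\hline\hline
General & $O(\sqrt{\log\tw})$ & \cite{fhl} & $n^{O(1)}$\\
 & $1+\eps$ & \cite{kl} & $\tw^{O(\tw/\eps)}n^{O(1)}$\\
\hline
Planar & $3/2$ & \cite{st94} & $n^{O(1)}$\\
 & $1+\eps$ & \textbf{Theorem \ref{thm:surface}} & $n^{O(1/\eps)}$\\
\hline
Euler genus $g$ & $O_g(1)$ & \cite{fhl} & $n^{O(1)}$\\
 & $1+\eps$ & \textbf{Theorem \ref{thm:surface}} & $n^{O((g+1)/\eps)}$\\
\hline
$H$-minor-free & $O_H(1)$ & \cite{fhl} & $n^{O(1)}$\\
 & $1+\eps$ & \textbf{Theorem \ref{thm:minor}} & $n^{O_H(1/\eps)}$\\
\hline
\end{tabular}
\caption{Approximating treewidth. The new results are in bold.}
\label{fig:results}
\end{figure}

\subsection{Our results}

We give a deterministic \PTAS{} for the treewidth of planar graphs,
with running time $n^{O(1/\eps)}$. It outputs a tree decomposition,
and not only an estimate of the width. More precisely, for any integer
$\ell\ge1$ we get width $\tw(G)+O(\ell)$ in time
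$n^{O(1+\tw(G)/\ell)}$.

The same algorithm works on every surface. Using the graph minor
structure theorem, we then obtain a \PTAS{} for every proper
minor-closed class. Figure~\ref{fig:results} compares these results
with earlier work.

\subsection{Technical contribution}

\paragraph*{Cuts with a short encoding.}
Our starting point is the approximation scheme of Adamaszek, Har-Peled
and Wiese \cite{ahw} for independent sets of polygons. They split the
unknown optimal solution along closed curves. Such a curve can be
long, but it consists of few pieces, each determined by a small sample
of the solution. Hence all the curves can be enumerated.

An optimal tree decomposition of a planar graph can also be described
by closed curves. On each curve we sample about every $\ell$th point,
where $\ell=\Theta(\eps\cdot\tw(G))$. We then join consecutive samples
by a fixed curve through as few vertices as possible. The new curve
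has no more vertices than the old one, and it is encoded by
$O(1/\eps)$ points.

\paragraph*{Keeping the errors from adding up.}
In \cite{ahw}, whatever a cut damages is discarded, and the losses add
up over a recursion of logarithmic depth. We cannot discard vertices,
and an optimal decomposition can have linear depth. Moreover, the new
curves may cross themselves and each other. We therefore add regions
modulo two. Changing one sample point then changes a region by a
triangle with a short boundary. The inside of such a triangle can be
as hard as the whole graph, so we postpone it to a recursive call. We
show that all these triangles can be taken to be light with respect to
the boundary of the current subproblem. As a result, every subproblem
has a boundary of size $O(\ell)$, and the total error is $O(\ell)$.

\paragraph*{Extension to excluded minors.}
The structure theorem builds minor-free graphs from embedded graphs by
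adding apices and vortices and taking clique sums. We show that
passing to suitable embedded parts changes the treewidth only by an
additive constant.

\subsection{Related techniques}

The cuts of \cite{ahw} were carried over to packing and covering
problems in planar graphs in \cite{mp,plw}. Replacing a family of
curves by broken geodesics is Birkhoff's curve shortening
\cite{birkhoff}. The description of tree decompositions by curves is
due to Bouchitt\'e, Mazoit and Todinca \cite{bmt} in the plane, and to
Mazoit \cite{mazoit} on surfaces. Lemma~\ref{lem:carving} is a version
of their results, which we prove in the form we need.
Lemma~\ref{lem:merge} is an algorithmic form of the Menger argument
behind the duality theorem for treewidth \cite{st93,bd}. The recursion
on a small boundary set is that of Robertson and Seymour \cite{rs13},
and our choice of light sides is in the spirit of their tangles
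\cite{rs10}. Thilikos and Wiederrecht \cite{tw} used decompositions
along curves to show that vortices have an additive effect on
branchwidth; Lemma~\ref{lem:vortex} follows this idea. The main new
step is the straightening argument of Sections~\ref{sec:spokes}
and~\ref{sec:structural}.

\paragraph*{Paper organization.}
Section~\ref{sec:ptas} gives the algorithm for embedded graphs,
assuming one structural lemma. That lemma is proved in
Section~\ref{sec:cuts}. Section~\ref{sec:minor} treats minor-free
graphs, and Section~\ref{sec:conclusions} lists some open questions.

\section{A \PTAS{} for planar and bounded genus graphs}
\label{sec:ptas}

Graphs are simple unless we call them multigraphs. For $U\subseteq V$,
let $N(U)$ be the set of vertices outside $U$ with a neighbor in $U$,
and let $N[U]=U\cup N(U)$. The \emph{sum} $A+B$ of two sets of edges
is their symmetric difference.

Embeddings are given combinatorially, see \cite{mt}. Thus every face
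of a connected embedded graph is a disk, and a connected subgraph
inherits an embedding of no larger Euler genus. A reader interested
only in planar graphs can set $g=0$ throughout.

\subsection{Cuts and the structural lemma}

Let $G$ be a connected loopless multigraph, embedded with Euler genus
$g$. A \emph{corner} is an angle between two consecutive edges at a
vertex. The \emph{radial graph} $R$ has a node for each vertex and
each face of $G$. Each corner is an edge of $R$, joining its vertex to
its face. So $R$ is bipartite, it is drawn on the same surface, and
its faces correspond to the edges of $G$.

For $A\subseteq E$, let $\partial A$ be the subgraph of $R$ formed by
the corners that have exactly one of their two edges in $A$. All its
degrees are even, and $\partial(A+B)=\partial A+\partial B$. The
vertices of $G$ on $\partial A$ are those with an edge in $A$ and an
edge outside $A$; we denote this set by $\md(A)$. We have
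$\partial A=\emptyset$ only for $A=\emptyset$ and $A=E$. A subgraph of
$R$ \emph{bounds} if it equals $\partial A$ for some $A$. In that case
$A$ and $E\setminus A$ are its two \emph{sides}. By Euler's formula,
the cycle space of $R$ over $\mathbb{Z}_2$ has dimension $|E|-1+g$.
The subgraphs that bound thus form a subspace of codimension $g$.

Fix integers $k,\ell\ge1$, and let $K=k+2\ell$. An embedded graph is
\emph{reduced} if it is $2$-connected and every cycle of $R$ with at
most $3\ell$ edges bounds. In particular, every $2$-connected plane
graph is reduced. For now, let $G$ be reduced, and fix a nonempty set
$W\subseteq V$.

\begin{defn}
A \emph{cut} is a pair $(B,Y)$, with $B\subseteq E$ and
$Y\subseteq V$, such that $\md(B)\subseteq Y$. Its \emph{interior} is
the set of vertices outside $Y$ whose edges are in $B$. This is a
union of components of $G-Y$. The cut is \emph{cheap} if
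$|Y|\le2\ell$ and its interior has at most $\frac34|W|$ vertices
of~$W$.
\end{defn}

\begin{defn}
\label{def:derivable}
Let $\F$ be a family of subsets of $V$. The \emph{derivable} cuts are
those obtained by the following rules.
\begin{compactenum}[\quad(A)]
\item A cheap cut $(B,Y)$ with $Y\in\F$ is derivable.
\item Let $(B_1,Y_1)$ and $(B_2,Y_2)$ be derivable, and let
$(B_1+B_2,Y)$ be a cut with $Y\in\F$. If some $X\in\F$ contains
$Y\cup Y_1\cup Y_2$, then $(B_1+B_2,Y)$ is derivable.
\end{compactenum}
\end{defn}

\begin{lemma}[Structural lemma]
\label{lem:structural}
Given a reduced graph $G$ of Euler genus $g$, one can compute in
$n^{O(g+1+k/\ell)}$ time a family $\F$ of vertex sets of size at most
$K$ with the following property. If $\tw(G)<k$, then for every
nonempty $W\subseteq V$ the cut $(E,\emptyset)$ is derivable.
\end{lemma}

We prove Lemma~\ref{lem:structural} in Section~\ref{sec:cuts}. The
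rest of this section turns it into an algorithm.

\subsection{From cuts to decompositions}

The cuts in a derivation need not be nested, so they do not directly
form a tree decomposition. We repair this with Menger's theorem.

\begin{defn}
A \emph{partial decomposition} of $D\subseteq V$ is a rooted tree
decomposition of $G[N[D]]$ whose root bag contains $N(D)$. Some of its
leaves, other than the root, are marked as \emph{open}. We require
that
\begin{compactenum}[\quad(A)]
\item the bag of every node that is not open has size at most $K$, and
\item if an open leaf has bag $Z$ and its parent has bag $Z_0$, then
$|Z\cap Z_0|\le2\ell$ and $|(Z\setminus Z_0)\cap W|\le\frac34|W|$.
\end{compactenum}
\end{defn}

A node whose bag is contained in its parent's bag can be contracted
into the parent without violating these conditions. We always do so,
which leaves at most $n+1$ nodes.

The algorithm keeps a \emph{list} of vertex sets, each stored with a
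partial decomposition. A set $U$ is \emph{covered} if every component
of $G[U]$ is contained in some set of the list.

\begin{lemma}
\label{lem:merge}
Let $U,X\subseteq V$ be such that $N(U)\subseteq X$, $|X|\le K$, and
$U\setminus X$ is covered. Then one can compute a superset of $U$,
together with a partial decomposition of it, in time polynomial in $n$
and the length of the list.
\end{lemma}

\begin{proof}
Every component $C$ of $G[U\setminus X]$ has $N(C)\subseteq X$. Pick a
set $D\supseteq C$ from the list, and look for $|N(C)|$
vertex-disjoint paths from $N(C)$ to $N(D)$ in $G[N[D]]-C$.

Suppose that for some $C$ there are no such paths. By Menger's
theorem, we find a set $S$ with $|S|<|N(C)|$ that separates $N(C)$
from $N(D)$ in that graph. Let $C'$ be the component of $G-S$ that
contains $C$. Then $C'\subseteq D$ and $N(C')\subseteq S$. Set
\[
U'=U\cup C'\qquad\text{and}\qquad X'=(X\setminus N[C'])\cup N(C').
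\]
Since $N(C)\subseteq X\cap N[C']$, we have $|X'|<|X|$. Also,
$N(U')\subseteq X'$. The set $U'\setminus X'$ consists of $C'$ and a
subset of $U\setminus X$ with no neighbor in $C'$, so it is covered.
We restart with $U'$ and $X'$. This happens at most $|X|$ times.

So assume that the paths exist for every $C$. Fix $C$, and let $P_x$
be the path that starts at $x\in N(C)$. In the partial decomposition
of $D$, replace each bag $Z$ by
\[
Z'=(Z\cap C)\cup\{x\in N(C) : P_x\text{ meets }Z\}.
\]
This corresponds to contracting the paths and deleting all other
vertices outside $C$, so it gives a tree decomposition of $G[N[C]]$.
No bag grows. Every path ends in the old root bag, so the new root bag
contains $N(C)$. Consider an open leaf with bag $Z$ and parent bag
$Z_0$. A path that meets $Z$ also meets the root bag, and hence it
meets $Z\cap Z_0$. Therefore $|Z'\cap Z_0'|\le|Z\cap Z_0|$ and
$Z'\setminus Z_0'\subseteq Z\setminus Z_0$. We thus have a partial
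decomposition of $C$.

Finally, attach the roots of these decompositions, for all $C$, to a
new root with bag $X\cap N[U]$. The result is a partial decomposition
of $U$.
\end{proof}

\begin{lemma}
\label{lem:dp}
If $(E,\emptyset)$ is derivable, then one can compute a partial
decomposition of $V$ in time polynomial in $n$ and $|\F|$.
\end{lemma}

\begin{proof}
A \emph{piece} is a component of $G-Y$, for some $Y\in\F$. Initially,
the list holds every piece $U$ with $|N(U)|\le2\ell$ and
$|U\cap W|\le\frac34|W|$. Its partial decomposition has root bag
$N(U)$ and one open leaf with bag $N[U]$.

Now repeat the following step while possible. Find an uncovered piece
$U$ and a set $X\in\F$ that satisfy the assumptions of
Lemma~\ref{lem:merge}, and add the resulting superset of $U$ to the
list. Each step covers a new piece, so there are at most $n|\F|$
steps.

We claim that in the end the interior of every derivable cut is
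covered. For rule (A) this holds from the start. For rule (B), let $U$
be a component of the interior of $(B_1+B_2,Y)$. It is a piece, and
$N(U)\subseteq Y\subseteq X$. Let $C$ be a component of
$G[U\setminus X]$. As $C$ is connected and avoids $Y_i$, the set $B_i$
contains all or none of the edges incident to $C$, for $i=1,2$. These
edges are in $B_1+B_2$. Hence $C$ lies in the interior of $(B_1,Y_1)$
or of $(B_2,Y_2)$, which are covered by induction. So $U\setminus X$
is covered. Since no further step is possible, $U$ is covered as well.

The interior of $(E,\emptyset)$ is the connected set $V$, so $V$ is in
the list.
\end{proof}

\subsection{The algorithm}

We describe a procedure that either finds a tree decomposition with
bags of size $k+O((g+1)\ell)$, or correctly reports that
$\tw(G)\ge k$.

\paragraph*{Reduced graphs.}
Compute the family $\F$ of Lemma~\ref{lem:structural}. A recursive
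call receives a connected set $C$ with $|N(C)|\le8\ell+3$. It returns
a tree decomposition of $G[N[C]]$ with $N(C)$ in the root bag. The
first call has $C=V$.

Pick any $v\in C$, and let $W=N(C)\cup\{v\}$. Run the algorithm of
Lemma~\ref{lem:dp} on the whole graph $G$, with this set $W$. If it
fails, report that $\tw(G)\ge k$. Otherwise, take the partial
decomposition of $V$, intersect all bags with $N[C]$, and add $W$ to
all of them. This is a tree decomposition of $G[N[C]]$, and it remains
to replace its open leaves.

Let $Z$ and $Z_0$ be the original bags of an open leaf and its parent.
Let $L=(Z\setminus Z_0)\cap(C\setminus\{v\})$. These are exactly the
vertices of the new leaf bag that are missing from the new parent bag.
For each component $C'$ of $G[L]$, the set $N(C')$ lies in the new
parent bag, and
\[
|N(C')|\le|Z\cap Z_0|+|(Z\setminus Z_0)\cap W|
\le2\ell+\tfrac34(8\ell+4)=8\ell+3.
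\]
Delete the leaf, recurse on each such $C'$, and attach the returned
roots to the parent. In the final decomposition, all bags have size at
most $K+8\ell+4=k+10\ell+4$.

\paragraph*{Arbitrary embedded graphs.}
We decompose the blocks of $G$ separately, and join the results
without increasing the width. Blocks with at most two vertices are
trivial, so let $G$ be $2$-connected.

We look for a cycle of $R$ with at most $3\ell$ edges that does not
bound. A cycle through a node $x$ is a sum of fundamental cycles of a
breadth first search tree rooted at $x$, none of them longer than the
cycle itself. So it suffices to test the fundamental cycles of one
such tree for each $x$. If we find none, then $G$ is reduced.

Otherwise, the cycle is a simple closed curve that does not separate
the surface. It meets $G$ in a set $S$ of at most $2\ell$ vertices.
Cutting along it and capping the holes with disks lowers the Euler
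genus. We recurse on $G-S$, and add $S$ to every bag. This recursion
has depth at most $g$. Hence all bags have size at most
\[
k+(2g+10)\ell+4\le k+c\ell,\qquad\text{where } c=2g+14.
\]
If a subgraph is reported to have treewidth at least $k$, then the
same holds for $G$.

\paragraph*{Running time.}
In a reduced graph, the sets $C'$ created by one call are disjoint
subsets of $C\setminus\{v\}$. Thus no two calls pick the same vertex
$v$, and there are at most $n$ calls. The reduced graphs that we
process are edge-disjoint. By Lemmas~\ref{lem:structural}
and~\ref{lem:dp}, the procedure takes $n^{O(g+1+k/\ell)}$ time.

\paragraph*{Approximation ratio.}
Try $k=1,2,\ldots$ until a decomposition is found. If $\eps(k-1)<c$,
use the exact algorithm of \cite{acp} for width $k-1$. Otherwise, run
the procedure with $\ell=\lfloor\eps(k-1)/c\rfloor$. Either way, the
time is $n^{O((g+1)/\eps)}$. We stop with $k-1\le\tw(G)$, and the
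width is at most $k-1+\eps(k-1)\le(1+\eps)\tw(G)$.

\medskip
This proves our first result.

\begin{theorem}
\label{thm:surface}
Let $G$ be a graph with $n$ vertices, given with an embedding of Euler
genus $g$, and let $0<\eps\le1$. One can compute a tree decomposition
of $G$ of width at most $(1+\eps)\tw(G)$ in $n^{O((g+1)/\eps)}$ time.
For planar graphs, the time is $n^{O(1/\eps)}$.

Moreover, for any integer $\ell\ge1$, one can compute a tree
decomposition of width at most $\tw(G)+(2g+14)\ell$ in
$n^{O(g+1+\tw(G)/\ell)}$ time.
\end{theorem}

\section{Carvings and cuts with a short encoding}
\label{sec:cuts}

We now prove Lemma~\ref{lem:structural}. Section~\ref{sec:carving}
describes an optimal decomposition by curves in the radial graph.
Section~\ref{sec:spokes} defines the family $\F$ and shows how to
straighten a single arc. Section~\ref{sec:structural} straightens the
entire decomposition.

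\subsection{Describing a decomposition by curves}
\label{sec:carving}

A \emph{carving} of an embedded multigraph $G$ is a tree whose leaves
are the edges of $G$, and whose inner nodes have degree three. An
inner node splits $E$ into three parts $A_1,A_2,A_3$. Its
\emph{frame} is the subgraph
$\Theta=\partial A_1\cup\partial A_2\cup\partial A_3$ of $R$. Every
edge of $\Theta$ lies in exactly two of the three boundaries, and all
degrees in $\Theta$ are at least two. In the plane, the frames given
by the next lemma consist of three paths with common ends, as in
\cite{bmt}.

\begin{lemma}
\label{lem:carving}
Let $G$ be a connected multigraph with at least three edges and no
loops or bridges, embedded with Euler genus at most $g$. Given a tree
decomposition of $G$ with bags of size at most $k$, one can compute in
polynomial time a carving in which every frame $\Theta$
\begin{compactenum}[\quad(A)]
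\item contains at most $k$ vertices of $G$, and
\item has at most $g+2$ components, and satisfies
$\sum_{x\in\Theta}(\deg_\Theta x-2)\le2g+2$.
\end{compactenum}
\end{lemma}

\begin{proof}
Let $G^+$ be the chordal graph obtained by making every bag a clique.
Its cliques have at most $k$ vertices. Let $M$ be the \emph{medial
graph}: its nodes are the edges of $G$, and each corner joins its two
edges. We maintain a tree with leaf set $E$, and with inner degrees at
least three, under the following invariant:
\begin{quote}
If a tree edge splits $E$ into $A$ and $E\setminus A$, then both sets
are connected in $M$, and $\md(A)$ is a clique of $G^+$.
\end{quote}
We start with a star. Here the invariant holds, since for every edge
$e$ the graph $G-e$ is connected, and hence so is $M-e$.

Consider a node of degree at least four, and the partition of $E$ that
it induces. Let $Q$ be obtained from $M$ by contracting each part. By
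the invariant, $Q$ is $2$-connected. We will divide the nodes of $Q$
into two connected sets, each with at least two nodes, so that the
vertices of $G$ with edges on both sides form a clique of $G^+$. We
can then split the tree node in two and keep the invariant. Let $Z$ be
the set of vertices of $G$ that have edges in at least two parts.

Suppose that $Z$ is a clique. Take any node $x$ of $Q$, and a neighbor
$y$ that is not a cut node of $Q-x$. Such a neighbor exists in any end
block of $Q-x$. Then $\{x,y\}$ and its complement are as required.

Otherwise, let $a,b\in Z$ be nonadjacent in $G^+$. As $G^+$ is
chordal, a minimal set $S$ separating $a$ from $b$ is a clique. Let
$C$ be the component of $G^+-S$ that contains $a$. Let $A$ be the
union of the parts $P$ for which $\md(P)$ meets $C$. A vertex of
$\md(A)$ lies in $\md(P)$ for a part outside $A$, so it is not in $C$.
It also lies in the clique $\md(P)$ of a part inside $A$, so it has a
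$G^+$-neighbor in $C$. Thus $\md(A)\subseteq S$.

The parts with an edge at $a$ all belong to $A$, and no part with an
edge at $b$ does. Each of these two groups has at least two parts, and
is connected in $Q$. Viewing $A$ as a set of nodes of $Q$, let $A'$ be
its component that contains the first group. Let $B$ be the component
of $Q-A'$ that contains the second group. Then both $B$ and $Q-B$ are
connected. Every corner between them joins $A'$ to a part outside $A$,
so $\md(B)\subseteq\md(A)\subseteq S$. This is the required division.

We stop when all inner degrees are three. A vertex of $G$ on a frame
belongs to at least two of the three cliques $\md(A_i)$. Any two such
vertices thus share a clique. So together they form a clique, which
proves (A).

For (B), suppose that $\partial B\subseteq\Theta$. Each $A_i$ is
connected in $M$, so $B$ is a union of some of the $A_i$. The bounding
subgraphs of $\Theta$ therefore form a space of dimension at most two,
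and the cycle space of $\Theta$ has dimension at most $g+2$. Every
component of $\Theta$ contains a cycle, so there are at most $g+2$
components. Also, $\Theta$ has at most $g+1$ more edges than nodes,
which gives the bound on the degrees.
\end{proof}

\subsection{Spokes and light triangles}
\label{sec:spokes}

From here until the end of the section, $G$ is reduced. Then $R$ has
no parallel edges. Indeed, two parallel edges would bound a set $A$
with $|\md(A)|=1$, and $G$ would have a cut vertex.

For every two nodes $x,y$ of $R$ at distance at most $\ell$, fix a
shortest path $\pi(x,y)=\pi(y,x)$ between them. We call it a
\emph{spoke}. The spoke $\pi(x,x)$ is a single node, and every edge of
$R$ is a spoke. Let
\[
m=\lceil2k/\ell\rceil+6g+7.
\]

\begin{defn}
The family $\F$ consists of all sets $Y$ with $|Y|\le K$, such that
$Y$ is the set of vertices of $G$ on some collection of at most $2m+1$
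spokes. In particular, $\emptyset\in\F$.
\end{defn}

A member of $\F$ is encoded by the ends of its spokes, so $\F$ can be
listed in $n^{O(m)}$ time. Now fix a nonempty set $W$, and assume that
$\tw(G)<k$. We have to derive the cut $(E,\emptyset)$.

Let each vertex of $W$ choose one of its edges. For $B\subseteq E$,
let $\mu(B)$ be the number of vertices of $W$ whose chosen edge is in
$B$. Then $\mu(E)=|W|$, and the interior of a cut $(B,Y)$ has at most
$\mu(B)$ vertices of $W$.

A \emph{triangle} is a triple $x,y,z$ of nodes of $R$, not necessarily
distinct, at pairwise distance at most $\ell$. Its three spokes form a
closed walk with at most $3\ell$ edges. The set $Y_{xyz}$ of vertices
of $G$ on this walk has size at most $2\ell$, so it is in $\F$. The
sum of the three spokes is a disjoint union of cycles of length at
most $3\ell$, so it bounds.

Suppose that for some triangle both sides of this sum have
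$\mu\le\frac34|W|$. With $Y_{xyz}$, they form two cheap cuts. Their
sum is $E$, so $(E,\emptyset)$ is derivable and we are done. We may
therefore assume that every triangle has a side $\tau(x,y,z)$ with
\[
\mu(\tau(x,y,z))<|W|/4.
\]
We call it the \emph{light side}. It is unique, so it does not depend
on the order of the three nodes, and it is empty if two of them
coincide. The cut $(\tau(x,y,z),Y_{xyz})$ is cheap, and hence
derivable.

\begin{lemma}
\label{lem:tetra}
If $o,o',x,y$ are at pairwise distance at most $\ell$, then
\[
\tau(o,x,y)+\tau(o',x,y)=\tau(o,o',x)+\tau(o,o',y).
\]
\end{lemma}

\begin{proof}
Let $B$ be the sum of the four sets. Each of the six spokes occurs
twice in $\partial B$, so $B=\emptyset$ or $B=E$. As the four sets are
light, $\mu(B)<|W|$. Hence $B=\emptyset$.
\end{proof}

An \emph{arc} is a path $\alpha=x_0x_1\cdots x_r$ of $R$, possibly
closed, with $1\le r\le\ell$. Its spoke is $\pi(x_0,x_r)$. The next
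lemma chooses a region between each arc and its spoke. These regions
need not be light, but they are consistent with the light sides.

\begin{lemma}
\label{lem:arc}
One can assign to every arc $\alpha$ a set $L(\alpha)\subseteq E$,
independent of the direction of $\alpha$, such that the following
hold.
\begin{compactenum}[\quad(A)]
\item $\partial L(\alpha)$ is the sum of $\alpha$ and its spoke.
\item If $\alpha$ is a single edge, then $L(\alpha)=\emptyset$.
\item If $\alpha$ has ends $x,z$, and an inner node $y$ splits it into
$\alpha_1$ and $\alpha_2$, then
$L(\alpha)+L(\alpha_1)+L(\alpha_2)=\tau(x,y,z)$.
\end{compactenum}
\end{lemma}

\begin{proof}
The nodes of $\alpha=x_0\cdots x_r$ are at pairwise distance at most
$\ell$. For a node $o$ of $\alpha$, set
\[
L(\alpha)=\tau(o,x_0,x_r)+\sum_{i=1}^r\tau(o,x_{i-1},x_i).
\]
This does not depend on $o$. Indeed, if $o$ is replaced by $o'$, then
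by Lemma~\ref{lem:tetra} the change is a sum in which each of the
terms $\tau(o,o',x_i)$, for $0\le i\le r$, occurs twice.

In $\partial L(\alpha)$ the spokes $\pi(o,x_i)$ cancel, which gives
(A). If $r=1$, the two terms are equal, which gives (B). For (C), use
$o=y$ for all three arcs. The terms of the individual edges cancel.
What remains is $\tau(y,x,z)+\tau(y,x,y)+\tau(y,y,z)=\tau(x,y,z)$.
\end{proof}

\subsection{Straightening a carving}
\label{sec:structural}

\begin{defn}
Let $\Theta$ be a subgraph of $R$ with all degrees at least two. A
\emph{sample} of $\Theta$ is a set $P$ of its nodes, such that
\begin{inparaenum}[(i)]
\item $P$ contains all nodes of degree more than two,
\item $P$ meets every component, and
\item cutting $\Theta$ at $P$ leaves paths with at most $\ell$ edges.
\end{inparaenum}
These paths are the \emph{arcs of the sample}. Let $Y(\Theta,P)$ be
the set of vertices of $G$ on their spokes.
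\end{defn}

A spoke has the same ends as its arc, and is no longer. Since $R$ is
bipartite, it has no more vertices of $G$ among its inner nodes than
the arc has. No two arcs share an inner node, and so
\begin{equation}
\label{eq:size}
|Y(\Theta,P)|\le\text{the number of vertices of $G$ on $\Theta$.}
\end{equation}

For a set $A\ne\emptyset,E$ of edges, and a sample $P$ of
$\partial A$, define the \emph{straightened cut}
\[
\kappa(A,P)=\Bigl(A+\sum_\alpha L(\alpha),\ Y(\partial A,P)\Bigr),
\]
where the sum is over the arcs of the sample. By
Lemma~\ref{lem:arc}~(A), the boundary of its edge set is the sum of
the spokes of these arcs. So it is indeed a cut.

\begin{lemma}
\label{lem:resample}
Let $|\md(A)|\le k$, and let $P$ and $P'$ be samples of $\partial A$
with at most $m$ arcs each. If $\kappa(A,P)$ is derivable, then so is
$\kappa(A,P')$.
\end{lemma}

\begin{proof}
Go from $P$ to $P\cup P'$ by adding one node at a time, and then to
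$P'$ by deleting one node at a time. A sample has no more nodes than
arcs, and each added node creates one more arc. So all the samples on
the way have at most $2m$ arcs. By \eqref{eq:size}, the vertex sets of
their straightened cuts are in $\F$.

Consider two consecutive samples $Q$ and $Q\cup\{y\}$, where $y$
splits an arc with ends $x,z$. By Lemma~\ref{lem:arc}~(C), the edge
sets of the two straightened cuts differ by $\tau(x,y,z)$. Let $X$
consist of $Y(\partial A,Q\cup\{y\})$ and the vertices of $G$ on
$\pi(x,z)$. It comes from at most $2m+1$ spokes and has size at most
$k+\ell$, so $X\in\F$. It contains $Y_{xyz}$ and the vertex sets of
both straightened cuts. By Definition~\ref{def:derivable}~(B), either
of these two cuts can be derived from the other and the cheap cut
$(\tau(x,y,z),Y_{xyz})$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:structural}]
Apply Lemma~\ref{lem:carving} to a tree decomposition of $G$ with bags
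of size at most $k$. We first check that every frame $\Theta$ has a
sample with at most $m$ arcs. Each edge of $\Theta$ has exactly one
end in $V$, so $\Theta$ has at most $2k+2g+2$ edges. The degrees that
exceed two sum to at most $3(2g+2)$. Cut $\Theta$ at these nodes, and
at one node of each component that is a cycle. This leaves at most
$(3g+3)+(g+2)$ paths. Cutting them into arcs gives at most
$(2k+2g+2)/\ell+4g+5\le m$ arcs.

Root the carving at a leaf $e_0$. For every other node, let $A$ be the
set of leaves in its subtree. We prove, from the bottom up, that
$\kappa(A,P)$ is derivable for every sample $P$ of $\partial A$ with
at most $m$ arcs. Since $\partial A$ lies in a frame,
$|\md(A)|\le k$. By Lemma~\ref{lem:resample}, it thus suffices to
handle one such sample.

At a leaf, $A=\{uv\}$ and $\partial A$ is a cycle of length four. Let
$P$ consist of its four nodes. By Lemma~\ref{lem:arc}~(B), we have
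$\kappa(A,P)=(A,\{u,v\})$. This cut has an empty interior, so it is
cheap and derivable.

At an inner node, $A=A_1+A_2$, where $A_1$ and $A_2$ belong to the two
children. The frame is
$\Theta=\partial A_1\cup\partial A_2\cup\partial A$. Take a sample $Q$
of $\Theta$ with at most $m$ arcs. The three boundaries have even
degrees, so each of them is a union of arcs of $Q$. Hence $Q$
restricts to samples $P_1,P_2,P$ of
$\partial A_1,\partial A_2,\partial A$. Every arc lies in exactly two
of the three boundaries. It follows that the edge set of $\kappa(A,P)$
is the sum of the edge sets of $\kappa(A_1,P_1)$ and
$\kappa(A_2,P_2)$. These two cuts are derivable by induction. The
vertex sets of all three cuts are contained in $X=Y(\Theta,Q)$. By
\eqref{eq:size}, these sets and $X$ are in $\F$. So $\kappa(A,P)$ is
derivable.

Finally, let $e_0=uv$. The child of the root has
$A=E\setminus\{e_0\}$. Sampling all four nodes of $\partial A$ shows
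that $(E\setminus\{e_0\},\{u,v\})$ is derivable. Adding the cheap cut
$(\{e_0\},\{u,v\})$ gives $(E,\emptyset)$.
\end{proof}

\section{A \PTAS{} for minor-free graphs}
\label{sec:minor}

We now reduce the problem for $H$-minor-free graphs to
Theorem~\ref{thm:surface}. Each step of the reduction may change the
width by an additive constant, but not by a constant factor.

\subsection{The structure theorem}

\begin{defn}
A graph $\Gamma$ is \emph{$h$-almost embeddable} if, after deleting at
most $h$ vertices (the \emph{apices}), it can be written as
$\Gamma_0\cup\Gamma_1\cup\dots\cup\Gamma_q$, with $q\le h$, such that
the following hold.
\begin{compactenum}[\quad(A)]
\item $\Gamma_0$ is drawn without crossings in a surface of Euler
genus at most $h$. The graphs $\Gamma_1,\ldots,\Gamma_q$ (the
\emph{vortices}) are pairwise disjoint.
\item The surface contains disjoint closed disks
$\Delta_1,\ldots,\Delta_q$. The disk $\Delta_i$ meets the drawing
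exactly in the common vertices of $\Gamma_0$ and $\Gamma_i$. These
\emph{attachment vertices} lie on its boundary.
\item If $u_1,\ldots,u_r$ are the attachment vertices of $\Gamma_i$,
in their order around $\Delta_i$, then $\Gamma_i$ has a path
decomposition with bags $Z_1,\ldots,Z_r$ of size at most $h$, where
$u_j\in Z_j$.
\end{compactenum}
The \emph{core} of $\Gamma$ is $\Gamma_0$ without its attachment
vertices. It is an induced subgraph of $\Gamma$.
\end{defn}

We use the structure theorem of Robertson and Seymour \cite{rs16}, in
its algorithmic form \cite{dhk,gkr}.

\begin{theorem}[\cite{rs16,dhk,gkr}]
\label{thm:rs}
For every graph $H$ there is an integer $h\ge1$ such that every
$H$-minor-free graph $G$ has a tree decomposition, with bags $V_t$, as
follows. Adjacent bags share at most $h$ vertices. For each node $t$,
the graph obtained from $G[V_t]$ by making $V_t\cap V_{t'}$ a clique,
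for every neighbor $t'$ of $t$, is $h$-almost embeddable. For fixed
$H$, the decomposition and the almost embeddings can be computed in
polynomial time.
\end{theorem}

\subsection{Adding the vortices}

\begin{lemma}
\label{lem:vortex}
Given an $h$-almost embedded graph $\Gamma$, and a tree decomposition
of its core with bags of size at most $k$, where $k\ge1$, one can
compute in polynomial time a tree decomposition of $\Gamma$ with bags
of size $k+O(h^3)$.
\end{lemma}

\begin{proof}
The apices can be added to all bags at the end, so assume that there
are none. Subdivide every edge of $\Gamma_0$ between two attachment
vertices, and add to $\Gamma_0$ a pendant edge at every attachment
vertex. The core gains only isolated vertices. The original graph is a
minor of the new one, so it suffices to decompose the new one.

Shrink each disk $\Delta_i$ to a point. This merges the attachment
vertices on it into one vertex $s_i$. Then double every edge of the
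drawing. We get an embedded multigraph $\Gamma^*$ with no loops or
bridges. Adding $s_1,\ldots,s_q$ to all bags of the decomposition of
the core gives a decomposition of $\Gamma^*$ with bags of size at most
$k+h$. We treat each component of $\Gamma^*$ separately, together with
its vortices. A component with fewer than three edges accounts for
only $O(h)$ vertices of $\Gamma$. For any other component, compute the
carving of Lemma~\ref{lem:carving}.

We associate a nonempty set $E_v$ of edges of $\Gamma^*$ with each
vertex $v$ of $\Gamma$. If $v$ is in the core, $E_v$ consists of the
edges at $v$. If $v$ is in the vortex $\Gamma_i$, it consists of the
edges that come from those attachment vertices $u_j$ for which
$v\in Z_j$. In this case $E_v$ is an interval in the cyclic order
around $s_i$. Each edge at $s_i$ lies in at most $h$ of these
intervals.

Put $v$ in the bags of the minimal subtree of the carving that
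contains $E_v$. The sets of two adjacent vertices intersect, so this
is a tree decomposition. A leaf bag has at most $h+1$ vertices.

Consider an inner node with frame $\Theta$. Its bag contains $v$ if
and only if $E_v$ meets at least two of the three parts. By
Lemma~\ref{lem:carving}~(A), this holds for at most $k+h$ vertices of
the core. If it holds for a vertex $v$ of $\Gamma_i$, then the
interval $E_v$ contains both edges of a corner of $\Theta$ at $s_i$.
By Lemma~\ref{lem:carving}~(B), there are at most $2h+4$ such corners,
and each accounts for at most $h$ vertices. Hence the bag has at most
$k+h+h^2(2h+4)$ vertices.
\end{proof}

\subsection{Bounding the treewidth of the core}

A core can have edges that are not in $G$, and it need not be a minor
of $G$. We need its treewidth to be close to that of $G$ all the same.

\begin{defn}
Let $U\subseteq V$, and let $\mathcal{C}$ be a family of disjoint
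connected subsets of $V\setminus U$. The graph obtained from $G[U]$ by
making $N(C)\cap U$ a clique, for every $C\in\mathcal{C}$, is a
\emph{torso} of $G$.
\end{defn}

Note that an induced subgraph of a torso is again a torso.

\begin{lemma}
\label{lem:torso}
If a torso $\Gamma$ of $G$ has Euler genus $g$, then
$\tw(\Gamma)\le\tw(G)+4g+4$.
\end{lemma}

\begin{proof}
We use induction on $|U|$. The claim is trivial for $|U|\le5$. If a
clique, possibly empty, separates $\Gamma$, then $\tw(\Gamma)$ is
attained on a proper induced subgraph, and we are done. So assume that
there is no such clique, and fix an embedding of Euler genus $g$.

Suppose that some $3$-cycle of $\Gamma$ is not contractible. Deleting
its vertices leaves a connected graph, which lies in one piece of the
surface cut along the cycle. This graph has Euler genus less than $g$.
By induction, $\tw(\Gamma)\le3+\tw(G)+4(g-1)+4$, as required.

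Otherwise every $3$-cycle bounds a disk, and all the other vertices
are on one side of it. If they are inside the disk, then $\Gamma$ is
planar, so the surface is a sphere and the other side is a disk too.
Thus every $3$-cycle bounds a face. It follows that $\Gamma$ has no
$K_4$, since its four faces would make up the entire surface. So every
$C\in\mathcal{C}$ has at most three neighbors in $U$.

For each $3$-cycle of the form $N(C)\cap U$, place one new vertex in
its face and join it to the three vertices. Then delete the edges of
all these cycles. The resulting graph $G'$ is connected and has Euler
genus at most $g$. It is a minor of $G$. Indeed, each new vertex is
obtained by contracting its set $C$, and each remaining edge of
$\Gamma$ that is not in $G$ has its own set $C$ with exactly two
neighbors in $U$.

Double the edges of $G'$, and apply Lemma~\ref{lem:carving} with
$k=\tw(G)+1$. For a vertex $v$, let $T_v$ be the minimal subtree of
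the carving that contains the edges at $v$. These subtrees define a
tree decomposition of $G'$ with bags of size at most $k$.

Let $y$ be a new vertex, with neighbors $a,b,c$. Take three leaves
$ya,yb,yc$ of the carving, and let $t_y$ be the node where the paths
between them meet. Extend $T_a$, $T_b$ and $T_c$ from these leaves to
$t_y$, and remove $y$ from all bags. Doing this for every $y$ gives a
tree decomposition of $\Gamma$. The three extensions lie in $T_y$ and
meet only at $t_y$. So this step enlarges only the bag of $t_y$, and
by at most two. The edges at $y$ meet all three parts at $t_y$, so $y$
has degree at least three in the frame of $t_y$. By
Lemma~\ref{lem:carving}~(B), any one node is $t_y$ for at most $2g+2$
vertices $y$. Hence all bags have size at most $k+4g+4$.
\end{proof}

\subsection{The result}

\begin{theorem}
\label{thm:minor}
Fix a graph $H$. Given an $H$-minor-free graph $G$ with $n$ vertices,
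and $0<\eps\le1$, one can compute a tree decomposition of $G$ of width
at most $(1+\eps)\tw(G)$ in $n^{O_H(1/\eps)}$ time.
\end{theorem}

\begin{proof}
Compute the decomposition of Theorem~\ref{thm:rs}. For a node $t$, let
$G_t$ be the torso on $V_t$ defined by the components of $G-V_t$. The
neighborhood of such a component lies in $V_t\cap V_{t'}$ for some
neighbor $t'$ of $t$. So $G_t$ is a spanning subgraph of the graph in
Theorem~\ref{thm:rs}, and it inherits an $h$-almost embedding. Its
core is a torso of $G$, and by Lemma~\ref{lem:torso} it has treewidth
at most $\tw(G)+4h+4$. Apply Theorem~\ref{thm:surface} to the core,
with parameter $\eps/2$, and then apply Lemma~\ref{lem:vortex}. This
gives a decomposition of $G_t$ of width at most
$(1+\eps/2)\tw(G)+O(h^3)$.

It remains to join these decompositions. Root the tree, and let $S_t$
be the intersection of $V_t$ with the parent bag; at the root,
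$S_t=\emptyset$. A recursive call receives a node $t$ and a connected
set $C$, where $N(C)\subseteq S_t$ and the vertices of $C$ occur only
in the subtree of $t$. It returns a decomposition of $G[N[C]]$ with
$N(C)$ in the root bag. We start with the root and the components
of~$G$.

Restrict the decomposition of $G_t$ to $N[C]$, and add $N(C)$ to all
its bags. Each component $C'$ of $G[C\setminus V_t]$ is a component of
$G-V_t$. Thus $N(C')$ is a clique of $G_t$, and so it lies in one of
these bags. Also, $C'$ occurs only in the subtree of one child $t'$,
and $N(C')\subseteq S_{t'}$. Recurse on $t'$ and $C'$, and attach the
result to that bag. The calls at any one node have disjoint sets $C$,
so there are polynomially many calls. Each bag grows by at most $h$.

The final width is at most $(1+\eps/2)\tw(G)+c_H$, where $c_H=O(h^3)$.
This is at most $(1+\eps)\tw(G)$, unless $\tw(G)<2c_H/\eps$. That case
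is detected and solved exactly in $n^{O_H(1/\eps)}$ time by the
algorithm of \cite{acp}.
\end{proof}

\section{Conclusions}
\label{sec:conclusions}

We showed that treewidth has a \PTAS{} on planar graphs, and on every
proper minor-closed class. On general graphs it has none, unless
$\mathrm{P}=\mathrm{NP}$ \cite{bonnet}. The proof shows that cuts with
a short encoding remain useful when nothing can be discarded and the
recursion is deep.

Our results do not decide the complexity of computing the treewidth of
planar graphs exactly. We also do not know whether the running time
can be improved to $f(\eps)\,n^{O(1)}$. Finally, it is natural to ask
for similar schemes for pathwidth and treedepth. Our argument does not
give them, because it postpones each light triangle to a separate
branch of the decomposition, where the full width is available again.

\begin{thebibliography}{99}
\small

\bibitem{ahw}
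A.~Adamaszek, S.~Har-Peled, and A.~Wiese.
Approximation schemes for independent set and sparse subsets of
polygons. \emph{J. ACM}, 66(4), 2019. arXiv:1703.04758.

\bibitem{acp}
S.~Arnborg, D.~G. Corneil, and A.~Proskurowski.
Complexity of finding embeddings in a $k$-tree.
\emph{SIAM J. Algebraic Discrete Methods}, 8(2), 1987.

\bibitem{bd}
P.~Bellenbaum and R.~Diestel.
Two short proofs concerning tree-decompositions.
\emph{Combin. Probab. Comput.}, 11(6), 2002.

\bibitem{birkhoff}
G.~D. Birkhoff.
Dynamical systems with two degrees of freedom.
\emph{Trans. Amer. Math. Soc.}, 18, 1917.

\bibitem{bodlaender}
H.~L. Bodlaender.
A linear-time algorithm for finding tree-decompositions of small
treewidth. \emph{SIAM J. Comput.}, 25(6), 1996.

\bibitem{bonnet}
\'E.~Bonnet.
Treewidth inapproximability and tight ETH lower bound.
In \emph{Proc. STOC}, 2025.

\bibitem{bmt}
V.~Bouchitt\'e, F.~Mazoit, and I.~Todinca.
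Chordal embeddings of planar graphs.
\emph{Discrete Math.}, 273, 2003.

\bibitem{dhk}
E.~D. Demaine, M.~Hajiaghayi, and K.~Kawarabayashi.
Algorithmic graph minor theory: Decomposition, approximation, and
coloring. In \emph{Proc. FOCS}, 2005.

\bibitem{dhnrt}
E.~D. Demaine, M.~Hajiaghayi, N.~Nishimura, P.~Ragde, and
D.~M. Thilikos.
Approximation algorithms for classes of graphs excluding
single-crossing graphs as minors.
\emph{J. Comput. Syst. Sci.}, 69(2), 2004.

\bibitem{fhl}
U.~Feige, M.~Hajiaghayi, and J.~R. Lee.
Improved approximation algorithms for minimum weight vertex
separators. \emph{SIAM J. Comput.}, 38(2), 2008.

\bibitem{gkr}
M.~Grohe, K.~Kawarabayashi, and B.~Reed.
A simple algorithm for the graph minor decomposition -- logic meets
structural graph theory. In \emph{Proc. SODA}, 2013.

\bibitem{kt}
F.~Kammer and T.~Tholey.
Approximate tree decompositions of planar graphs in linear time.
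\emph{Theoret. Comput. Sci.}, 645, 2016.

\bibitem{korhonen}
T.~Korhonen.
A single-exponential time 2-approximation algorithm for treewidth.
In \emph{Proc. FOCS}, 2021.

\bibitem{kl}
T.~Korhonen and D.~Lokshtanov.
An improved parameterized algorithm for treewidth.
In \emph{Proc. STOC}, 2023.

\bibitem{mp}
D.~Marx and M.~Pilipczuk.
Optimal parameterized algorithms for planar facility location problems
using Voronoi diagrams. In \emph{Proc. ESA}, 2015.

\bibitem{mazoit}
F.~Mazoit.
Tree-width of hypergraphs and surface duality.
\emph{J. Combin. Theory Ser. B}, 102(3), 2012.

\bibitem{mt}
B.~Mohar and C.~Thomassen.
\emph{Graphs on Surfaces}. Johns Hopkins University Press, 2001.

\bibitem{plw}
M.~Pilipczuk, E.~J. van Leeuwen, and A.~Wiese.
Quasi-polynomial time approximation schemes for packing and covering
problems in planar graphs. \emph{Algorithmica}, 82, 2020.

\bibitem{rs10}
N.~Robertson and P.~D. Seymour.
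Graph minors. X. Obstructions to tree-decomposition.
\emph{J. Combin. Theory Ser. B}, 52(2), 1991.

\bibitem{rs13}
N.~Robertson and P.~D. Seymour.
Graph minors. XIII. The disjoint paths problem.
\emph{J. Combin. Theory Ser. B}, 63(1), 1995.

\bibitem{rs16}
N.~Robertson and P.~D. Seymour.
Graph minors. XVI. Excluding a non-planar graph.
\emph{J. Combin. Theory Ser. B}, 89(1), 2003.

\bibitem{st93}
P.~D. Seymour and R.~Thomas.
Graph searching and a min-max theorem for tree-width.
\emph{J. Combin. Theory Ser. B}, 58(1), 1993.

\bibitem{st94}
P.~D. Seymour and R.~Thomas.
Call routing and the ratcatcher.
\emph{Combinatorica}, 14(2), 1994.

\bibitem{tw}
D.~M. Thilikos and S.~Wiederrecht.
Approximating branchwidth on parametric extensions of planarity.
In \emph{Proc. WG}, 2024.

\bibitem{wapl}
Y.~Wu, P.~Austrin, T.~Pitassi, and D.~Liu.
Inapproximability of treewidth and related problems.
\emph{J. Artif. Intell. Res.}, 49, 2014.

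\end{thebibliography}

\end{document}
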